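# Robust transitivity of time-one maps of Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension and for every $r>1$, which Anosov flows have a $C^r$-robustly transitive time-one map. They are exactly the transitive flows whose strong foliations are not jointly integrable. Every small perturbation of such a map, conservative or not, has both strong foliations minimal. This covers all geodesic flows in negative curvature. We also prove that partially hyperbolic automorphisms of Heisenberg 3-manifolds are $C^r$-robustly mixing for $r>1$, a statement known to be false for $r=1$.

## 1. Introduction

Throughout, $M$ is a closed connected manifold. A diffeomorphism is *$C^r$-robustly transitive* if every $C^r$-close diffeomorphism is topologically transitive. We consider three old questions.

1. Is the time-one map of the geodesic flow of a negatively curved surface robustly transitive? See [GPS], [W, Problem 1] and [HHU, Problem 4]. The last reference asks the same for partially hyperbolic automorphisms of 3-dimensional nilmanifolds.
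2. Is the time-one map of a transitive Anosov flow that is not a suspension robustly transitive [BG]?
3. Can the time-one map of an Anosov flow be approximated by Axiom A diffeomorphisms [PP, Problem 20]?

### Previous results

Bonatti and Díaz [BD] showed that the time-one map of a transitive Anosov flow is a limit of robustly transitive diffeomorphisms. Crovisier and Potrie [CP], using [ACW], proved that a $C^1$-open and dense set of partially hyperbolic diffeomorphisms with one-dimensional center either are robustly transitive or have a trapping region. Neither result describes a full neighborhood of a time-one map. In the opposite direction, Shi [S] proved that partially hyperbolic automorphisms of Heisenberg 3-manifolds are $C^1$-limits of non-transitive Axiom A diffeomorphisms.

The best positive result is due to Tsujii and Zhang [TZ]. There is a large integer $s$ such that, for a $C^s$-open and $C^\infty$-dense set of volume-preserving Anosov flows in dimension three, the time-one map is $C^s$-robustly mixing. Their spectral method also gives statistical properties, which we do not address.

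### New results

We remove the assumptions of dimension three, volume preservation and genericity, and we lower the regularity to any $r>1$.

A $C^1$ diffeomorphism $f_0$ is *partially hyperbolic with isometric center* if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, with $\dim E^c=1$, and a continuous Riemannian metric $g_0$ such that everywhere
$$\|Df_0|_{E^s}\|<1,\qquad \|Df_0|_{E^c}\|=1,\qquad \|Df_0^{-1}|_{E^u}\|<1 .$$
Let $W^s,W^u$ be the strong foliations, and let $W^{s}_\rho(x),W^{u}_\rho(x)$ be the closed balls of radius $\rho$ in their leaves. The foliations are *jointly integrable* if for every $\eta>0$ there is $\rho>0$ such that
$$x_1\in W^u_\rho(x_0),\quad x_2\in W^s_\rho(x_1)\quad\Longrightarrow\quad W^u_\eta(x_2)\cap W^s_\eta(x_0)\ne\emptyset. \tag{1}$$

A foliation is *minimal* if all its leaves are dense. If $W^u$ is minimal, every sufficiently large unstable ball meets a given open set, so the diffeomorphism is topologically mixing. The same holds if $W^s$ is minimal.

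**Theorem A.** *Let $f_0$ be partially hyperbolic with isometric, orientable center. Assume that $f_0$ is topologically mixing and that its strong foliations are not jointly integrable. For every $\alpha\in(0,1]$ and $K>0$ there is a $C^1$-neighborhood of $f_0$ in which every $f$ with $\|f\|_{C^{1+\alpha}}\le K$ has a minimal strong foliation, and hence is topologically mixing.*

*If $f_0$ is the time-one map of a $C^\infty$ Anosov flow, the neighborhood can be chosen so that both strong foliations of every such $f$ are minimal.*

**Theorem B.** *Let $f_0$ be the time-one map of a $C^\infty$ Anosov flow on $M$, and let $1<r\le\infty$. The following are equivalent.*

* *(a) The flow is transitive and its strong foliations are not jointly integrable.*
* *(b) Every diffeomorphism $C^r$-close to $f_0$ has both strong foliations minimal.*
* *(c) $f_0$ is $C^r$-robustly transitive.*
* *(d) The flow is transitive and $f_0$ is not a $C^r$-limit of Axiom A diffeomorphisms.*

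**Corollary C.** *For every $r>1$, the following maps are $C^r$-robustly topologically mixing:*

1. *the time-one map of any contact Anosov flow, in particular of the geodesic flow of any closed negatively curved manifold;*
2. *the time-one map of any transitive Anosov flow that is not orbit equivalent to a suspension;*
3. *any partially hyperbolic automorphism of a Heisenberg 3-manifold.*

For $r>1$, this answers Questions 1 and 2, and answers Question 3 for all transitive flows. By Shi's theorem, the $C^{1+\alpha}$ bound cannot be dropped from Theorem A. We do not decide the $C^1$ question for geodesic flows.

### Method

Our method resembles the treatment of parabolic centers by Li and Xia [LX], for interval extensions of Anosov diffeomorphisms. They view neutral center dynamics as approximate translations, and use arbitrarily fine translation steps to force two center intervals to meet. Holonomy errors do no harm, because they decay exponentially while neutral center lengths do not.

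We use a similar error estimate, and work without periodic points and over finite times. As long as the center derivative stays close to $1$, iterates act on short center windows as approximate translations. The fine steps come from quadrilaterals of stable and unstable legs, as in Brin's work [Br]. We show that unstable and stable disks can be brought $B$ times closer at the cost of multiplying the time by $O(\log B)$ (Proposition 5). The argument is a finite-scale topological analogue of the invariance principle [AV].

If the center derivative stays close to $1$ forever, this gives minimality. Otherwise it grows at some stage. By then orbits can be steered so precisely that the growth can be used repeatedly (Proposition 6), as with property SH of Pujals and Sambarino [PS]. A scale-by-scale alternative of a similar kind appears in the KAM scheme of [DK].

## 2. Local geometry

Fix $f_0$ as in Theorem A. Replacing $f_0$ and $f$ by their squares if necessary, we assume that the orientation of $E^c$ is preserved. We may take the splitting of $f_0$ to be $g_0$-orthogonal. For a flow with generator $X$, we take $|X|_{g_0}=1$. Fix $\lambda<1<\Lambda$ such that, in the metric $g_0$,
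$$\|Df_0|_{E^s}\|<\lambda,\qquad \|Df_0^{-1}|_{E^u}\|<\lambda,\qquad \|Df_0^{\pm1}\|<\Lambda. \tag{2}$$

Every $f$ that is $C^1$-close to $f_0$ is partially hyperbolic. Its bundles and local strong leaves depend continuously on $f$ and on the point [HPS].

Given a metric, let $e$ be the positive unit vector field in $E^c_f$. A *center curve* is an integral curve of $e$. One passes through every point, by Peano's theorem, and we do not need uniqueness. A *center arc* $I$ is a compact, possibly degenerate, piece of a center curve, and $|I|$ is its length. Put
$$\varphi=\log\|Df\,e\|,\qquad S_k=\sum_{i=0}^{k-1}\varphi\circ f^i,\qquad a(n)=a_f(n)=\max_{0\le k\le n}\max_M|S_k| .$$
Thus $f^k$ changes center lengths by a factor between $e^{-a(n)}$ and $e^{a(n)}$ when $|k|\le n$.

**Lemma 1.** *For each $\theta\in(0,\frac1{10}]$ there are a smooth metric, a smooth vector field $Z$ with flow $Z_t$, a number $r_0\in(0,\frac1{10}]$, and a $C^1$-neighborhood $\mathcal U$ of $f_0$ with the following properties. We have $a_{f_0}(n)\le\theta/4$ for all $n$, and $|Z|\le2$. The map $Z_t$ is $2$-Lipschitz for $|t|\le r_0$. Every $f\in\mathcal U$ satisfies (2) and:*

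**(G1)** *For every center curve $\gamma$ and $|t|\le r_0$,*
$$d(\gamma(t),Z_t\gamma(0))\le\theta|t|,\qquad d(\gamma(t),\gamma(0))\ge(1-\theta)|t|.$$

**(G2)** *If $d(x,y)\le\rho\le r_0$, some center arc of length at most $(1+\theta)\rho$ joins $W^u_{2\rho}(x)$ to $W^s_{2\rho}(y)$.*

**(G3)** *There is $o\in M$ such that each $Z_t(o)$, $|t|\le r_0$, is joined to $o$ by at most eight legs. Each leg is a path of length at most $1$ in a leaf of $W^s$ or $W^u$.*

*Proof.* Take $\kappa\ll\theta$. Choose a smooth metric $\kappa$-close to $g_0$ and a smooth $Z$ that is $\kappa$-close to the unit center field of $f_0$. Then $a_{f_0}(n)=O(\kappa)$ uniformly in $n$.

At each $x$ use the chart
$$(v,t,w)\mapsto Z_t(\exp_x(v+w)),\qquad (v,t,w)\in E^s_{f_0}(x)\times\mathbb R\times E^u_{f_0}(x).$$
On a ball of uniform radius, and for $f$ near $f_0$, the metric is $O(\kappa)$-close to the Euclidean one, and the three bundles are $O(\kappa)$-close to the coordinate subspaces. This gives (G1).

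Local strong leaves are $O(\kappa)$-Lipschitz graphs in the chart. Let $\sigma^s_v(z)$ be the point of the local stable leaf of $z$ with first coordinate $v$. Let $\sigma^u_w(z)$ be the point of its local unstable leaf with last coordinate $w$.

For (G2), work in the chart at $x$, and let $y^s$ be the first coordinate of $y$. Let $Y$ be a smooth field $\kappa$-close to $e$. For $\xi=(v,t,w)$ put
$$F(\xi)=Y_t(\sigma^u_w(0))-\sigma^s_{y^s-v}(y)+y .$$
Then $F(\xi)=\xi+O(\kappa|\xi|)$. By Brouwer's theorem, $F(\xi)=y$ has a solution with $|\xi|\le(1+O(\kappa))|y|$. It gives an orbit segment of $Y$ joining the two local leaves. Let $Y\to e$ uniformly and apply the Arzelà–Ascoli theorem.

For (G3), fix $\eta\le1$ for which (1) fails for $f_0$ for every $\rho$. Take a very small $\rho\ll\eta$ and points $x_0,x_1,x_2$ violating (1). In the chart at $x_0$, write $x_1=\sigma^u_{w_1}(0)$ and $x_2=\sigma^s_{v_1}(x_1)$, using the leaves of $f_0$. Using now the leaves of $f$, define
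$$q_f(\tau,w)=\sigma^s_0\,\sigma^u_w\,\sigma^s_{\tau v_1}\,\sigma^u_{\tau w_1}(0),\qquad \tau\in[0,1],\ |w|\le\rho .$$
All four legs have length $O(\rho)$, so $q_{f_0}(1,w)\neq0$ for all $w$. Hence there is $c>0$ such that $|q_f(1,w)|\ge c$ for all $w$ and all $f$ near $f_0$.

The first coordinate of $q_f$ vanishes, and its last coordinate is $q_f^u=w+O(\kappa\rho)$. So $w\mapsto w-q^u_f(\tau,w)$ is a continuous family of self-maps of the ball $|w|\le\rho$. Browder's theorem [Bro] says that the set of pairs $(\tau,w)$ with $w$ fixed contains a connected set meeting both $\{\tau=0\}$ and $\{\tau=1\}$.

On this connected set, $q_f$ has the form $(0,t,0)$. At $\tau=0$ we have $q_f^u=w+O(\kappa|w|)$, which forces $w=0$ and $t=0$. At $\tau=1$ we have $|t|\ge c$. So four legs join $x_0$ to $Z_t(x_0)$ for all $t\in[0,c]$ or for all $t\in[-c,0]$. Let $o$ be the midpoint of that orbit segment, and take $r_0\le c/2$. ∎

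Replacing $f$ by $f^{-1}$ exchanges $s$ and $u$, replaces $S_k$ by $-S_k\circ f^{-k}$, and preserves $a(n)$ and (G1)–(G3). We use this symmetry freely.

The $C^{1+\alpha}$ bound enters only through the following standard fact.

**Lemma 2.** *There are a $C^1$-neighborhood $\mathcal U_0$ of $f_0$ and $\beta=\beta(f_0,\alpha)\in(0,1]$ with the following property. For every smooth metric and every $K$ there is $K_1$ such that*
$$|\varphi(x)-\varphi(y)|\le K_1d(x,y)^\beta$$
*whenever $f\in\mathcal U_0$ and $\|f\|_{C^{1+\alpha}}\le K$. The same bound holds for $f^{-1}$.*

*Proof.* Fix a smooth bundle $F$ close to $E^c_{f_0}\oplus E^u_{f_0}$. By domination, $(f^n)_*F$ is within $C\kappa_1^n$ of $E^c_f\oplus E^u_f$. By the chain rule, its $\alpha$-Hölder constant is at most $C(K)\Lambda_1^n$. Here $\kappa_1<1<\Lambda_1$ depend only on $\mathcal U_0$.

Choose $n$ with $(\kappa_1/\Lambda_1)^n$ comparable to $d(x,y)^\alpha$. This shows that $E^c_f\oplus E^u_f$ is uniformly Hölder, with an exponent independent of $K$. The same holds for $E^s_f\oplus E^c_f$, hence for the intersection $E^c_f$. It therefore holds for $\varphi$ and for $-\varphi\circ f^{-1}$. Changing the smooth metric affects only the constant. ∎

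We always take $\mathcal U\subset\mathcal U_0$.

## 3. Linking

In this section $\theta$ and the objects of Lemma 1 are fixed.

**Definition.** A map $f\in\mathcal U$ is *$(\ell,N)$-linked* if $\lambda^N\le\ell^2$ and, for all $x,y\in M$, some center arc of length at most $\ell$ joins $f^N(W^u_1(x))$ to $f^{-N}(W^s_1(y))$.

This property is the same for $f$ and $f^{-1}$.

**Lemma 3.** *For each $0<\ell\le r_0$ there is $N$ such that every $f$ sufficiently $C^1$-close to $f_0$ is $(\ell,N)$-linked.*

*Proof.* Cover $M$ by finitely many open balls $B_i$ of radius $\rho=\ell/11$. Since $f_0$ is mixing, there is $N$ with $\lambda^N\le\ell^2$ and $f_0^N(B_i)\cap B_j\ne\emptyset$ for all $i,j$. For $f$ near $f_0$ these intersections persist, and $a_f(N)\le\theta$.

Given $x,y$, choose $z$ with $d(z,x)\le2\rho$ and $d(f^Nz,f^{-N}y)\le2\rho$. By (G2), a center arc of length at most $2(1+\theta)\rho$ joins some $x'\in W^u_{4\rho}(x)$ to $W^s_{4\rho}(z)$. Applying $f^N$ gives $d(f^Nx',f^{-N}y)\le10\rho$. Now apply (G2) to $f^Nx'$ and $f^{-N}y$. ∎

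**Lemma 4 (steering).** *Suppose $f$ is $(\ell,N)$-linked and $a(2N)\le\theta$. For all $x,y\in M$ and $k\ge4N$, there is $x'\in W^u_{\ell^2}(x)$ such that a center arc of length at most $2\ell$ joins $f^kx'$ to $W^s_{\ell^2}(y)$.*

*Proof.* Apply the definition to $f^{k-3N}x$ and $f^{-N}y$, and push the resulting arc forward by $f^{2N}$. ∎

## 4. Refining the scale while the center is neutral

**Proposition 5.** *For each $B\ge2$ there are $\theta=\theta(B)\in(0,\frac1{10}]$ and an integer $Q=Q(B)\ge2$, with $Q=O(\log B)$, such that the following holds. Fix the objects of Lemma 1 for this $\theta$. There is $\ell_*>0$ such that, if $\ell\le\ell_*$, $f\in\mathcal U$ is $(\ell,N)$-linked and $a(QN)\le\theta$, then $f$ is $(\ell/B,QN)$-linked.*

*Proof.* We use a window size $L$ and a resolution $h$:
$$\delta=10^{-3},\qquad L=\frac{2\ell}\delta,\qquad h=\frac{\ell}{30B},\qquad H=\frac Lh=\frac{60B}\delta .$$
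The following constants depend only on $B$:
$$\varepsilon=\frac{\delta}{100H},\quad R=\log\frac1\varepsilon,\quad \theta=\frac{\varepsilon}{9RH},\quad J=\Big\lfloor\frac{\log (5H)}{\delta}\Big\rfloor,\quad Q=7J+9 .$$
Choose $\ell_*$ so small that $\ell\le\ell_*$ implies
$$2RL\le r_0,\qquad 40h\le\min(r_0,1-\lambda),\qquad \ell^2\le\min(\theta,\varepsilon h/2),\qquad \ell\le 1/B .$$
In particular $\lambda^{QN}\le\ell^4\le(\ell/B)^2$.

Fix $x_*\in M$ and define
$$V_n=f^n\big(W^u_{1-\lambda^n}(x_*)\big),\qquad \psi_n(y)=\Big(1-\frac{d(y,V_n)}h\Big)_+ .$$
Let $\nu$ be the probability measure $\frac12e^{-|t|}dt$ on $\mathbb R$, so that $\nu\{|t|>R\}=\varepsilon$. Write $\|\cdot\|$ for the norm of $L^1(\nu)$. The *pattern* of $V_n$ at $y$ and its *mass* are
$$P_n(y)(t)=\psi_n(Z_{tL}y),\qquad \mu_n(y)=\|P_n(y)\| .$$

**Step 1: four estimates.** We claim the following.

* (i) $\mu_n(Z_{sL}y)\ge e^{-|s|}\mu_n(y)$.
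* (ii) If $d(y,y')\le\varepsilon h$, then $\|P_n(y)-P_n(y')\|\le3\varepsilon$.
* (iii) If $N\le k\le QN$, then $\|(P_n(y)-P_{n+k}(f^ky))_+\|\le2\varepsilon$.
* (iv) If $4N\le k\le QN$, then $\min\mu_{n+k}\ge e^{-\delta}\max\mu_n-8\varepsilon$.

Estimate (i) is a change of variables. For (ii), note that $\psi_n$ is $h^{-1}$-Lipschitz with values in $[0,1]$. So the two patterns differ by at most $2\varepsilon$ on $[-R,R]$ and by at most $1$ elsewhere.

For (iii), we first show that
$$\psi_{n+k}(f^kz)\ge\psi_n(z)-5\theta\qquad\text{for all }z\in M. \tag{3}$$
We may assume $\rho=d(z,V_n)<h$. Let $x\in V_n$ be a nearest point. By (G2), a center arc of length at most $(1+\theta)\rho$ joins some $x'\in W^u_{2\rho}(x)$ to $W^s_{2\rho}(z)$. Since $2\rho\le1-\lambda$, we have $f^{-n}x'\in W^u_{1-\lambda^{n+1}}(x_*)$, and so $f^kx'\in V_{n+k}$. Therefore
$$d(f^kz,V_{n+k})\le\big(e^\theta(1+\theta)+2\lambda^k\big)\rho\le(1+5\theta)\rho,$$
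which gives (3).

Now let $\gamma$ be a center curve with $\gamma(0)=y$, and let $|t|\le R$. The curve $f^k\circ\gamma$ is a positively oriented center curve traversed with speed in $[e^{-\theta},e^\theta]$. By (G1),
$$d(\gamma(tL),Z_{tL}y)\le\theta RL,\qquad d(f^k\gamma(tL),Z_{tL}f^ky)\le3\theta RL .$$
Together with (3), this gives
$$P_{n+k}(f^ky)(t)\ge P_n(y)(t)-4\theta RH-5\theta\ge P_n(y)(t)-\varepsilon .$$
The set $\{|t|>R\}$ contributes at most another $\varepsilon$. This proves (iii).

For (iv), take any $x,y$ and let $x'$ be given by Lemma 4. By (ii) and (iii), $\mu_{n+k}(f^kx')\ge\mu_n(x)-5\varepsilon$. The center arc in Lemma 4 has length at most $2\ell=\delta L$. So by (G1) there is $|s|\le\delta$ with
$$d(y,Z_{sL}f^kx')\le\ell^2+\theta\delta L\le\varepsilon h .$$
Then (i) and (ii) give $\mu_{n+k}(y)\ge e^{-\delta}\mu_n(x)-8\varepsilon$.

The same proofs, with the same parameters, give (i)–(iv) for the patterns of the wider function $\tilde\psi_n=(1-d(\cdot,V_n)/(10h))_+$. We denote their masses by $\tilde\mu_n$.

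**Step 2: a time at which the mass is almost constant.** Put $m_j=\max\mu_{7Nj}$. If $y\in V_n$, then $P_n(y)(t)\ge1-2H|t|$. Hence $1/(5H)\le m_j\le1$ for every $j$. Since $e^{\delta(J+1)}>5H$, there is $j\le J$ with $m_{j+1}\le e^\delta m_j$.

Fix this $j$, and set $m=m_j$ and $n=(7j+5)N$. Note that $\varepsilon\le\delta m/20$. For $n'\in\{n-N,n,n+N\}$, estimate (iv) gives $\mu_{n'}\ge e^{-\delta}m-8\varepsilon$, and (iii) gives $\mu_{n'}\le m_{j+1}+2\varepsilon$. Thus
$$(1-2\delta)m\le\mu_{n'}(y)\le(1+2\delta)m\qquad\text{for all }y\in M. \tag{4}$$

**Step 3: the pattern is almost constant along both strong foliations.** Nonnegative functions $P,P'$ satisfy
$$\|P-P'\|=\|P'\|-\|P\|+2\|(P-P')_+\| .$$
So (iii) and (4) give, for every $y$ and both signs,
$$\|P_n(y)-P_{n\pm N}(f^{\pm N}y)\|\le4\delta m+4\varepsilon .$$
If $y'\in W^s_1(y)$, then $d(f^Ny,f^Ny')\le\lambda^N\le\varepsilon h$. If $y'\in W^u_1(y)$, the same holds with $f^{-N}$. In both cases, (ii) yields
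$$\|P_n(y)-P_n(y')\|\le8\delta m+11\varepsilon\le9\delta m .$$
By (G3), it follows that
$$\|P_n(Z_{sL}o)-P_n(o)\|\le72\,\delta m\qquad\text{for }|s|\le R. \tag{5}$$

**Step 4: the pattern fills most of the window.** Write $P=P_n(o)$ and $\Gamma=\{t:P(t)=0\}$. Observe that $P_n(Z_{sL}o)(t)=P(t+s)$. By (5), the integral $\int_\Gamma P(t+s)\,d\nu(t)$ is at most $72\delta m$ for $|s|\le R$. It is at most $1$ for every $s$. Integrating in $s$ against $\nu$, and using Fubini's theorem and (4), we get
$$(1-2\delta)m\,\nu(\Gamma)\le\int_\Gamma\mu_n(Z_{tL}o)\,d\nu(t)\le72\delta m+\varepsilon\le73\delta m .$$
Hence $\nu(\Gamma)<0.08$.

Wherever $\psi_n>0$ we have $\tilde\psi_n>0.9$. So $\tilde\mu_n(o)>0.8$. Apply (iv) to $\tilde\mu$ with $k=QN-n\ge4N$. This gives $\tilde\mu_{QN}(o)>\frac12$, and therefore
$$\nu\{t:\ d(Z_{tL}o,V_{QN})<10h\}>\tfrac12 . \tag{6}$$

**Step 5: conclusion.** Take any $y_*\in M$ and apply the same argument to $f^{-1}$, with the same point $o$. We obtain (6) for $V'=f^{-QN}(W^s_{1-\lambda^{QN}}(y_*))$.

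Two sets of $\nu$-measure greater than $\frac12$ intersect. So there are $x\in V_{QN}$ and $y\in V'$ with $d(x,y)<20h$. By (G2), a center arc of length at most $22h\le\ell/B$ joins $W^u_{40h}(x)$ to $W^s_{40h}(y)$. Since $40h\le1$, these balls lie in $f^{QN}(W^u_1(x_*))$ and $f^{-QN}(W^s_1(y_*))$ respectively. ∎

## 5. Growth of the center derivative gives minimality

We now fix the constants, in the following order. Put $\chi=\log(1/\lambda)/\log\Lambda$ and $A_1=4+4/\beta$. Choose $A_2$ with
$$\beta A_2>A_1+1,\qquad \chi\beta A_2>2 . \tag{7}$$
Since $Q(B)=O(\log B)$, we can choose $B$ with
$$B>Q(B)^{A_2}. \tag{8}$$
This determines $Q$ and $\theta$, then the objects of Lemma 1, and then $\ell_*$ and $K_1$.

From now on, $f\in\mathcal U$ and $\|f\|_{C^{1+\alpha}}\le K$. Call $(\ell,N)$ a *fine scale* for $f$ if
$$f\text{ is }(\ell,N)\text{-linked},\qquad a(4N)\le\theta,\qquad \ell\le N^{-A_2},\qquad N\ge N_* .$$
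Here $N_*\ge\max(120,4Q)$ is a constant independent of $f$. It is taken large enough for the estimates of this section and the next. In particular, by (7), we may assume
$$N^{A_1}K_1(11\ell)^\beta\le\frac1{2N}. \tag{9}$$
At a fine scale we write $b=a(4N)+1/N$. Note that $b\le\frac15$.

**Proposition 6.** *Let $(\ell,N)$ be a fine scale. If $\max S_k\ge b$ for some $k\le N^{A_1}$, then $W^s$ is minimal.*

*Proof.* Let $T$ be the least such $k$, and choose $p$ with $S_T(p)\ge b$. Since $T$ is least and $|\varphi|\le\theta$,
$$\max S_i\le\tfrac12\quad\text{and}\quad S_i(f^{T-i}p)\ge0\qquad\text{for }0\le i\le T. \tag{10}$$
Define
$$\Delta=\sup_{x,y\in M}\ \inf\{|I|:\ I\text{ is a center arc joining }W^u_\ell(x)\text{ to }W^s(y)\}.$$
Applying Lemma 4 to $x$ and $f^{4N}y$ with $k=4N$, and pulling the arc back, gives $\Delta\le3\ell$. We show that $\Delta=0$.

Fix $\Delta'\in(\Delta,4\ell)$ and $x,y\in M$. By Lemma 4 there is $x'\in W^u_{\ell^2}(x)$ such that $z=f^{4N}x'$ is joined to $W^s_{\ell^2}(p)$ by a center arc of length at most $2\ell$. By (10),
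$$d(f^iz,f^ip)\le2e^{1/2}\ell+\ell^2\le4\ell\qquad\text{for }0\le i\le T. \tag{11}$$
Choose a center arc $I$ with $|I|\le\Delta'$ joining a point $z'\in W^u_\ell(f^Tz)$ to $W^s(f^{4N+T}y)$.

We claim that for $0\le i\le T$,
$$|f^{-i}I|\le\exp\Big(-S_i(f^{T-i}p)+\frac1{2N}\Big)\Delta' . \tag{12}$$
This is clear for $i=0$. By (10), the right side is at most $5\ell$. Suppose (12) holds for the indices less than $i$. Then $|f^{-i}I|\le5e^\theta\ell\le6\ell$. So by (11), each arc $f^{-i'}I$ with $i'\le i$ lies within $11\ell$ of $f^{T-i'}p$. Lemma 2 and (9) now give (12) for $i$.

Take $i=T$ in (12) and pull back $4N$ more times:
$$|f^{-4N-T}I|\le\exp\Big(a(4N)-b+\frac1{2N}\Big)\Delta'=e^{-1/(2N)}\Delta' .$$
One endpoint of this arc is $f^{-4N-T}z'\in W^u_{2\ell^2}(x)\subset W^u_\ell(x)$, and the other lies in $W^s(y)$. Letting $\Delta'\downarrow\Delta$ gives $\Delta\le e^{-1/(2N)}\Delta$. So $\Delta=0$.

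Thus $\overline{W^s(y)}$ meets $W^u_\ell(x)$ for all $x,y$. Applying this to $f^nx$ and $f^ny$ shows that $\overline{W^s(y)}$ meets $W^u_{\lambda^n\ell}(x)$ for every $n$. Hence $x\in\overline{W^s(y)}$. ∎

By symmetry, $W^u$ is minimal if $\min S_k\le-b$ for some $k\le N^{A_1}$.

## 6. Near a flow, contraction forces expansion

This section is needed only for the last assertion of Theorem A. Assume that $f_0$ is the time-one map of a $C^\infty$ Anosov flow with generator $X$.

**Lemma 7.** *After shrinking $\mathcal U$, there is $\rho_0>0$ such that each $f\in\mathcal U$ has a nonempty family $\mathcal J$ of parametrized center arcs $c:[0,1]\to M$, of lengths in $[\frac12,2]$, with the following properties.*

1. *If $c\in\mathcal J$, then $f^{\pm1}\circ c\in\mathcal J$.*
2. *If $c\in\mathcal J$ and $y\in W^u_\rho(c(t))$ with $\rho\le\rho_0$, there is $c'\in\mathcal J$ with $c'(t)=y$ and $c'(s)\in W^u_{\rho'}(c(s))$ for all $s$, where $\rho'=\lambda^{-1}(\rho/\rho_0)^\chi$. The same holds for $W^s$.*

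*Proof.* The orbit foliation is smooth and normally hyperbolic, so the persistence theory of [HPS, §§6–7] applies. Each $f$ near $f_0$ has invariant foliations $W^c,W^{cs},W^{cu}$. The leaves of $W^{cu}$ are subfoliated by $W^c$ and $W^u$, and similarly for $W^{cs}$. There is also a leaf conjugacy to $f_0$ close to the identity.

In particular, let $\Phi$ be the unit-speed flow along $W^c$. Then $f(x)=\Phi_{\tau(x)}(x)$, where $\tau(x)$ is uniformly close to the length of the orbit segment $X_{[0,1]}(x)$. Let $\mathcal J$ consist of all increasing continuous parametrizations of the arcs $J_x=\Phi_{[0,\tau(x)]}(x)$.

The arcs $f(J_x)$ and $J_{fx}$ have the same endpoints and nearly the same length. Closed center leaves have length at least $r_0$, by (G1). So the two arcs coincide, which proves the first property.

For the second, let $x=c(t)$ and $y\in W^u_{\rho_0}(x)$. If $\rho_0$ and $\mathcal U$ are small, then $\Phi_s(x)$ and $\Phi_s(y)$ stay as close as we wish for $|s|\le3$. Indeed, by Gronwall's inequality both follow the same orbit of the smooth field $X/|X|$. By continuity in $s$, they also stay close inside their common $W^{cu}$-leaf.

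By the local product structure of $W^c$ and $W^u$ in that leaf, unstable holonomy carries $c$ to a parametrized center arc $c'$. It satisfies $c'(t)=y$, and $c'(s)$ is close to $c(s)$ in $W^u_1(c(s))$. The points $f(c'(0))$ and $c'(1)$ both lie in the local unstable leaf of $c(1)=f(c(0))$, and they are joined by a short center arc. Hence they are equal, and $c'\in\mathcal J$.

Finally, let $\rho\le\rho_0$ and $i=\lfloor\log(\rho_0/\rho)/\log\Lambda\rfloor$. Apply this construction to $f^i\circ c$ and $f^iy$, and pull back. The unstable distances become at most $\lambda^i\le\rho'$. The stable case is symmetric. ∎

**Proposition 8.** *Let $(\ell,N)$ be a fine scale. If $\min S_T\le-b$ for some $T\le N^2$, then $\max S_k\ge b$ for some $k\le N^{A_1}$.*

*Proof.* Suppose not. Then
$$S_k\le\tfrac15\quad\text{on }M\text{, for all }k\le N^{A_1}. \tag{13}$$
We will contract an arc of $\mathcal J$ piece by piece until it is too short.

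Choose $p$ with $S_T(p)\le-b$, and put $G=4N+T\le2N^2$. For any $y$, steer towards $p$ by Lemma 4. As in (11), now using (13), we get $y'\in W^u_{\ell^2}(y)$ with $d(f^{4N+i}y',f^ip)\le4\ell$ for $0\le i\le T$. By (9),
$$S_G(y')\le a(4N)-b+\frac1{2N}=-\frac1{2N}. \tag{14}$$

Put $\zeta=N^{-4/\beta}$. By (7), for $N_*$ large we have $\ell^2\le\rho_0$ and $\lambda^{-1}(\ell^2/\rho_0)^\chi\le\zeta$.

Take $c_0\in\mathcal J$. Divide $[0,1]$ into at most $3/\zeta$ intervals whose images under $c_0$ have length at most $\zeta$, and choose one parameter in each. List these parameters, repeating each one $20N$ times in a row, as $t_0,\dots,t_{n-1}$. Then
$$nG\le120N^{3+4/\beta}\le N^{A_1}.$$

Given $c_i\in\mathcal J$, use (14) and Lemma 7 to find $c_i'\in\mathcal J$ with
$$S_G(c_i'(t_i))\le-\frac1{2N},\qquad c_i'(s)\in W^u_\zeta(c_i(s))\ \text{ for all }s.$$
Set $c_{i+1}=f^G\circ c_i'$. At the end, let $c=f^{-nG}\circ c_n\in\mathcal J$.

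Since $\lambda^G\le\frac12$, downward induction on $i$ gives $f^{iG}c(s)\in W^u_{2\zeta}(c_i(s))$ for all $i$ and $s$. Pulling back from time $(i+1)G$, we obtain
$$d\big(f^{iG+k}c(s),f^kc_i'(s)\big)\le2\zeta\qquad\text{for }0\le k\le G .$$

The image under $c$ of each interval of the partition has diameter at most $5\zeta$. By (G1), it has length at most $10\zeta$. By (13), its first $nG$ iterates have length at most $13\zeta$. So if $s$ belongs to the interval in which $t_i$ was chosen, then for $N_*$ large
$$S_G(f^{iG}c(s))\le-\frac1{2N}+GK_1(15\zeta)^\beta\le-\frac1{4N}.$$

For each $s\in[0,1]$, this holds for $20N$ consecutive values of $i$. These contribute at most $-5$ to $S_{nG}(c(s))$. By (13), the times before and the times after contribute at most $\frac15$ each. Hence $S_{nG}\le-4$ on all of $c$, and $c_n$ has length at most $2e^{-4}<\frac12$. This contradicts $c_n\in\mathcal J$. ∎

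## 7. Proof of Theorem A

Choose $\ell_0\le\min(\ell_*,r_0)$. By Lemma 3, after shrinking $\mathcal U$, every $f\in\mathcal U$ is $(\ell_0,N_0)$-linked for some fixed $N_0$. Put
$$\ell_j=\ell_0B^{-j},\qquad N_j=N_0Q^j .$$
By (8), there is $j_0$ such that
$$\ell_j\le N_j^{-A_2}\ \text{ and }\ N_j\ge N_*\ \text{ for }j\ge j_0,\qquad \sum_{j\ge j_0}\frac1{N_j}\le\frac\theta2 .$$
Since $a_{f_0}(n)\le\theta/4$ for all $n$, we can shrink $\mathcal U$ a last time so that $a_f(4N_{j_0})\le\theta/2$ on $\mathcal U$.

Let $f\in\mathcal U$ with $\|f\|_{C^{1+\alpha}}\le K$. Consider, for $j\ge j_0$, the inequality
$$a(4N_{j+1})<a(4N_j)+\frac1{N_j}. \tag{15}$$
If (15) holds for all indices in $[j_0,j)$, then $a(4N_j)\le\theta$. In that case $j$ applications of Proposition 5 show that $f$ is $(\ell_j,N_j)$-linked. So $(\ell_j,N_j)$ is a fine scale.

*Case 1: (15) holds for every $j\ge j_0$.* Apply Lemma 4 at the scale $(\ell_j,N_j)$ to $f^{-4N_j}x$ and $y$. It shows that $W^u(x)$ passes within $3\ell_j$ of $y$. Since $\ell_j\to0$, the foliation $W^u$ is minimal. By symmetry, so is $W^s$.

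*Case 2: (15) first fails at $j$.* Then $(\ell,N)=(\ell_j,N_j)$ is a fine scale, and $\max|S_k|\ge b$ for some $k\le4QN\le N^2$. Proposition 6, applied to $f$ or to $f^{-1}$, shows that one strong foliation is minimal.

If $f_0$ is a time-one map, apply also Proposition 8 to $f$ or to $f^{-1}$. It shows that the sums $S_k$ with $k\le N^{A_1}$ take both a value at least $b$ and a value at most $-b$. So Proposition 6 applies to both $f$ and $f^{-1}$, and both foliations are minimal. ∎

## 8. Proofs of Theorem B and Corollary C

The next lemma is a smooth version of a result of Plante [Pl].

**Lemma 9.** *Let $X$ generate a transitive $C^\infty$ Anosov flow with jointly integrable strong foliations. Then $E^s\oplus E^u$ is the kernel of a smooth closed $1$-form, and the flow has a global cross-section. Moreover, its time-one map is a $C^\infty$-limit of Axiom A diffeomorphisms.*

*Proof.* For small $\rho$, put $\Sigma_x=\bigcup_{y\in W^u_\rho(x)}W^s_\rho(y)$. By local product structure, each $z$ near $x$ can be written as $X_t(z')$ with $z'\in\Sigma_x$, for a unique small $t=t_x(z)$. The function $t_x$ is continuous and has derivative $1$ along $X$. It is locally constant along $W^s$ by construction, and along $W^u$ by (1). So the differences $t_x-t_{x'}$ are locally constant.

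Choose finitely many such functions $t_i$ whose domains cover $M$, and a subordinate smooth partition of unity $(\rho_i)$. Put $u=\sum_j\rho_jt_j$. Each function $t_i-u=\sum_j\rho_j(t_i-t_j)$ is smooth. So the continuous function $u$ has a smooth derivative along $X$. For a transitive Anosov flow, the smooth Livšic theorem [LMM] says that such a function is smooth. Hence $\omega=dt_i$ is a globally defined smooth closed form, with $\omega(X)=1$ and kernel $E^s\oplus E^u$.

Approximate $\omega$ in $C^\infty$ by a closed form $\omega'$ with rational periods. Then $q\omega'=d\varpi$ for some positive integer $q$ and some submersion $\varpi:M\to\mathbb R/\mathbb Z$. The fibers of $\varpi$ are global cross-sections. The Anosov field $X'=X/\omega'(X)$ is $C^\infty$-close to $X$. Its time-one map preserves each fiber and is Anosov on it.

For small $\eta>0$, define
$$f(x)=X'_{1+\eta\sin(2\pi\varpi(x))}(x).$$
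This diffeomorphism is $C^\infty$-close to $X'_1$, and $\varpi\circ f=\varpi+q\eta\sin(2\pi\varpi)$. So the chain recurrent set of $f$ lies in the two fibers $\varpi^{-1}(0)$ and $\varpi^{-1}(\frac12)$. On each of them $f$ is Anosov, and the normal direction is uniformly expanded or contracted. The chain recurrent set is therefore hyperbolic, and $f$ is Axiom A. ∎

*Proof of Theorem B.*

(a)⇒(b). By Plante's alternative [Pl], a transitive Anosov flow either has minimal strong foliations or is a suspension with constant roof. The latter is jointly integrable. So $f_0$ has minimal strong foliations and is topologically mixing. Apply Theorem A with $\alpha=\min(1,r-1)$ and $K=\|f_0\|_{C^{1+\alpha}}+1$.

(b)⇒(c). A minimal strong foliation implies mixing.

(c)⇒(d). The flow is transitive because $f_0$ is. A transitive Axiom A diffeomorphism is Anosov, hence expansive. But every $f$ near $f_0$ preserves a circle, namely the continuation of a normally hyperbolic closed orbit [HPS]. No homeomorphism of the circle is expansive.

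(d)⇒(a). This follows from Lemma 9. ∎

*Proof of Corollary C.* A contact Anosov flow preserves a volume, so it is transitive. Its bundle $E^s\oplus E^u$ is the contact distribution, which is not integrable. By Lemma 9, the flows in items 1 and 2 therefore satisfy (a), and Theorem B applies.

A partially hyperbolic automorphism of a Heisenberg 3-manifold acts isometrically on the orientable central direction. It induces a hyperbolic automorphism of $\mathbb T^2$, so it is mixing [Pa]. The bundles $E^s$ and $E^u$ are spanned by invariant vector fields whose bracket is a nonzero central field. Small nondegenerate quadrilaterals therefore do not close, and (1) fails. Theorem A applies. ∎
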